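\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\gt}{\tilde{\mathfrak g}}
\newcommand{\nt}{\tilde{\mathfrak n}}
\newcommand{\p}{\mathfrak p}
\newcommand{\ka}{\kappa}
\newcommand{\Sm}{\mathcal S}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ann}{Ann}
\begin{document}

\title[A Hilbert basis theorem for affine Kac--Moody algebras]
{A Bernstein inequality and a Hilbert basis theorem \\ for affine Kac--Moody algebras}
\author{Claude}
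\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated smooth module over an affine Kac--Moody algebra at a negative or irrational level is Noetherian. No assumption is made on the action of the Cartan subalgebra, of the Sugawara operator or of the center of $U(\g)$, so wildly ramified modules are included. The proof rests on an analog of Bernstein's inequality: up to a polynomial factor, every nonzero smooth module grows at least as fast as the vacuum module. We also show that a finitely generated smooth module is separated by its smooth dual. The inequality and the Noetherian property are extended to all simple vertex algebras which are freely generated by finitely many even fields of positive weight.
\end{abstract}
\maketitle

\section{Introduction}

Fix a complex simple Lie algebra $\g$ of dimension $d$ and write $\gt$ for its untwisted affine Kac--Moody algebra. A $\gt$-module is smooth if each of its vectors is killed by $t^n\g[t]$ for some $n$. We denote by $\Sm_\ka$ the category of all smooth modules of central charge $\ka-h^\vee$. The purpose of this paper is to prove a finiteness theorem for the whole of $\Sm_\ka$.

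Such theorems are known for several subcategories when $\ka\notin\Q_{\ge0}$. Kazhdan and Lusztig \cite{KL} built their tensor category from modules of finite length with finite dimensional $L_0$-eigenspaces. Yakimov \cite{Y1,Y2} proved that the affine Harish-Chandra modules of Lian and Zuckerman have finite length. In \cite{Y2} he did this with an affine Jacquet functor, which reduces the question to the category $\mathcal O$. He also asked how far beyond Harish-Chandra modules his block decomposition extends, and pointed to the nonvanishing of Jacquet modules as a possible tool. Campbell and Dhillon \cite{CD} have since obtained the predicted linkage principle for positive energy modules. As they note, their categories do not see the wildly ramified part of $\Sm_\ka$.

These finite length results use that $L_0$ and the center of $U(\g)$ act locally finitely. Neither needs to hold for a smooth module, and little is known about smooth modules in general, see the introduction of \cite{FGXZ}. The algebra $U(\gt)$ is not Noetherian. Nevertheless we prove the following in section 4.1.

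\medskip
{\em Assume that the vacuum module of central charge $\ka-h^\vee$ is irreducible, which is the case for all $\ka\notin\Q_{\ge0}$. Then every submodule of a finitely generated module in $\Sm_\ka$ is finitely generated. Moreover, all such modules have finite Krull dimension.}
\medskip

This is the counterpart for affine Lie algebras of Bernstein's theorem that finitely generated smooth representations of a reductive $p$-adic group are Noetherian \cite{Be}. It shows that finitely generated smooth modules form an abelian category, and that every irreducible smooth module is defined by finitely many relations. As far as we know, it is new even for the positive energy module induced from $U(\g)$. Some hypothesis on the level is necessary, see Remark \ref{rlevels}.

The main step, carried out in section 3, is a lower bound for the size of a smooth module. Set
\begin{equation}\label{Phi}
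\Phi(q)=\prod_{i\ge1}(1-q^i)^{-d}.
\end{equation}
Let $V$ be generated by a nonzero vector killed by $t^n\g[t]$, $n\geq 1$. Filter $V$ by giving $xt^i$ the degree $n-i$, and let $h_V(q)$ be the Hilbert series of $\gr V$. Then $h_V(q)\le\Phi(q)$ for $0<q<1$. In the opposite direction:

\medskip
{\em If the vacuum module is irreducible, there is a constant $c>0$ such that}
\[
h_V(q)\ge c\,(1-q)^{4nd+2}\,\Phi(q),\qquad 1/2\le q<1 .
\]

The module $\gr V$ lives over a polynomial ring in infinitely many variables. The inequality says that every nonzero subquotient of $V$ is already visible in codimension at most $4nd+2$. In bounded codimension such a ring behaves like a Noetherian one, and the Noetherian property follows.

The model for the inequality is Joseph's proof of Bernstein's inequality for the Weyl algebra (see \cite[Chapter 8]{KLe}), in which a filtered piece of the algebra is embedded in a space of maps between filtered pieces of a module. We use the map $a\mapsto Y(a,z)v$ instead. Its injectivity for simple vertex algebras is well known \cite[Proposition 11.9]{DL}. What we need is a quantitative form, which bounds the order of vanishing of $Y(a,z)v$ at $z=0$.

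In section 4.2 we obtain a nonvanishing theorem of Jacquet type for arbitrary smooth modules.

\medskip
{\em Under the same assumption, every finitely generated $V\in\Sm_\ka$ satisfies
\[
\bigcap_{m\ge1}t^{-m}\g[t^{-1}]\,V=0 .
\]
Hence the smooth dual is a faithful functor on finitely generated smooth modules.}
\medskip

Section 5 extends the first two results beyond affine Lie algebras.

\medskip
{\em Finitely generated weak modules are Noetherian over every simple vertex operator algebra which is freely generated by finitely many even fields of positive weight.}
\medskip

This covers the Virasoro algebra away from the minimal model central charges, and the universal $W$-algebras at all noncritical levels where they are simple.

Apart from standard facts about vertex algebras and commutative rings, the only outside input in the main proofs is the irreducibility criterion of Gorelik and Kac \cite{GK}. The commutative algebra is collected in the appendix.

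Three questions remain open here. We do not know the best exponent in the inequality, whether the smooth dual is exact, or whether the Noetherian property holds over the simple quotients of the reducible vacuum modules.

\section{Preliminaries on smooth modules and vertex operators}

\subsection{Smooth modules}
The algebra $\gt=\g[t,t^{-1}]\oplus\C K$ has the bracket
\begin{equation}\label{bracket}
[x_i,y_j]=[x,y]_{i+j}+i\,\delta_{i,-j}(x,y)K,\qquad x_i:=xt^i,
\end{equation}
where long roots have square length $2$. We call the elements $x_i$ modes. For $n,m\ge1$ set
\[
\nt_+^n=t^n\g[t],\qquad \nt_-^m=t^{-m}\g[t^{-1}],\qquad \nt_\pm=\nt_\pm^1 .
\]
On all modules $K$ acts by $\ka-h^\vee$, where $h^\vee$ is the dual Coxeter number. A module $V\in\Sm_\ka$ is finitely generated if and only if it is a quotient of a finite direct sum of copies of
\[
\V^{(n)}=U(\gt)\otimes_{U(\nt_+^n\oplus\C K)}\C
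\]
for some $n\ge1$.

\subsection{The vacuum module}
Let $\V=U(\gt)\otimes_{U(\g[t]\oplus\C K)}\C\one$. It is graded by weight, $\V=\bigoplus_{j\ge0}\V_j$, with $x_i$ lowering the weight by $i$. If $p(j)=\dim\V_j$, then $\sum_jp(j)q^j=\Phi(q)$.

\begin{theorem}[Gorelik--Kac \cite{GK}]\label{tGK}
Let $r^\vee$ be the ratio of the square lengths of a long and a short root. The module $\V$ is reducible if and only if $r^\vee\ka$ is a nonnegative rational number which is not the inverse of an integer.
\end{theorem}

Let $U(\nt_+)_j$ be the component of $U(\nt_+)$ which lowers the weight by $j$. It has dimension $p(j)$. Define a pairing by
\begin{equation}\label{pairing}
ua=\langle u,a\rangle\one,\qquad u\in U(\nt_+)_j,\ a\in\V_j .
\end{equation}
If $\V$ is irreducible, this pairing is perfect. Indeed, for $a\ne0$ we have $\one\in U(\nt_-)U(\g)U(\nt_+)a$, and the component of weight $0$ shows that $U(\nt_+)_j\,a\ne0$.

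The space $\V$ is a vertex algebra and its modules are the objects of $\Sm_\ka$, see \cite{LL}. Put $x(z)=\sum_ix_iz^{-i-1}$. For a vector $v$ in a smooth module $V$ and $a\in\V$, the series $Y(a,z)v$ lies in $V((z))$. We will use the formulas
\begin{align}
Y(x^1_{-m_1}\cdots x^p_{-m_p}\one,z)
&={:}\,\frac{\partial_z^{m_1-1}x^1(z)}{(m_1-1)!}\cdots\frac{\partial_z^{m_p-1}x^p(z)}{(m_p-1)!}\,{:}\,,\label{field}\\
[x_m,Y(a,z)]&=\sum_{i\ge0}\binom mi z^{m-i}\,Y(x_ia,z).\label{comm}
\end{align}

\subsection{Filtrations}
Fix $n\ge1$ and put
\[
\deg x_i=n-i .
\]
Weightings of this kind are standard, compare \cite[Section 3]{FGXZ}. Let $R=S(\g[t,t^{-1}]/\nt_+^n)$. It is a graded polynomial ring with $d$ variables in each positive degree, so its Hilbert series is $\Phi(q)$.

\begin{definition}\label{dfilt}
An {\em $n$-filtration} of $W\in\Sm_\ka$ is an exhaustive increasing filtration by finite dimensional subspaces $F_jW$, zero for $j<0$, with the following property. A mode of degree $\delta$ maps $F_jW$ to $F_{j+\delta}W$, and to $F_{j+\delta-1}W$ if $\delta\le0$. Its Hilbert series is
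\[
h_W(q)=\sum_{j\geq 0}\dim(F_jW/F_{j-1}W)\,q^j .
\]
\end{definition}

Submodules and quotients inherit $n$-filtrations.

Suppose that $V$ is generated by vectors $v_1,\dots,v_r$ killed by $\nt_+^n$. Let $F_jV$ be the span of all products of modes of total degree at most $j$, applied to these vectors. We call this the {\em standard filtration}.

\begin{lemma}\label{lstandard}
The standard filtration is an $n$-filtration, and $\gr V$ is a graded quotient of the free $R$-module $E=R^r$.
\end{lemma}

\begin{proof}
By \eqref{bracket}, commuting two modes produces terms whose degree is smaller by at least $n$. Hence $F_jV$ is spanned by ordered monomials of degree at most $j$, in which the modes of degree $\le0$ stand on the right. These modes kill the generators, so only monomials in modes of positive degree contribute. Thus $F_jV$ is finite dimensional, and is zero for $j<0$. The modes act on $\gr V$ by commuting operators. Those of degree $\le0$ kill the generators of $\gr V$ and therefore act by zero.
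\end{proof}

For a submodule $N\subset V$ we denote by $I(N)\subset E$ the preimage of $\gr N\subset\gr V$. It is a graded $R$-submodule. If $N\subset N'$, then
\begin{equation}\label{grsub}
\gr(N'/N)\cong I(N')/I(N).
\end{equation}

\section{A Bernstein inequality for smooth modules}

In sections 3 and 4 the standing assumption is that
\[
\V\ \text{is irreducible.}
\]
We fix $n\ge1$ and put $C=4nd+2$.

\subsection{Growth of smooth modules}

\begin{theorem}\label{tgrowth}
For every nonzero $W\in\Sm_\ka$ with an $n$-filtration there is a constant $c>0$ such that
\[
h_W(q)\ge c\,(1-q)^C\,\Phi(q),\qquad 1/2\le q<1 .
\]
\end{theorem}

Let $p(j,l)$ be the number of PBW monomials of weight $j$ in $U(\nt_-)$ with more than $l$ factors. The corresponding number for $U(\nt_+)_j$ is the same. Theorem \ref{tgrowth} follows from the next lemma, whose proof is given after that of the theorem.

\begin{lemma}\label{lkey}
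Let $V\in\Sm_\ka$ be generated by a nonzero vector $v$ killed by $\nt_+^n$, and give $V$ the standard filtration. Then for all $j,l\ge0$,
\begin{equation}\label{key}
p(j)-2p(j,l)\le\sum_{i=0}^{j+2nl}\dim F_iV .
\end{equation}
\end{lemma}

\noindent{\em Proof of Theorem \ref{tgrowth}.}
Let $j_0$ be minimal with $F_{j_0}W\ne0$, and choose $0\ne v\in F_{j_0}W$. Then $\nt_+^nv=0$. The standard filtration of $V=U(\gt)v$ satisfies $F_jV\subset F_{j+j_0}W$. Since $h_W(q)/(1-q)=\sum_j\dim(F_jW)q^j$, we get $h_W(q)\ge q^{j_0}h_V(q)$. So it suffices to treat $V$.

Multiply \eqref{key} by $q^j$ and sum over $j$. This gives
\begin{equation}\label{summed}
\Phi(q)-2\sum_jp(j,l)q^j\le\frac{q^{-2nl}\,h_V(q)}{(1-q)^2}.
\end{equation}
A monomial of weight $j$ with $p>l$ factors satisfies $q^j\le q^{l/2}q^{j-p/2}$. Therefore
\begin{equation}\label{tail}
\sum_jp(j,l)q^j\le q^{l/2}\prod_{i\ge1}(1-q^{i-1/2})^{-d}\le q^{l/2}(1-q^{1/2})^{-d}\,\Phi(q).
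\end{equation}
Given $q\in[1/2,1)$, let $l$ be the least positive integer with
\[
q^{l/2}\le\tfrac14(1-q^{1/2})^d .
\]
By \eqref{tail}, the left side of \eqref{summed} is at least $\Phi(q)/2$. By the minimality of $l$,
\[
q^{2nl}\ge\Bigl(\tfrac14q^{1/2}(1-q^{1/2})^d\Bigr)^{4n}\ge c'(1-q)^{4nd},
\]
where $c'>0$ depends only on $n$ and $d$. Hence $h_V(q)\ge\frac12c'(1-q)^{4nd+2}\Phi(q)$. \qed

\medskip
\noindent{\em Proof of Lemma \ref{lkey}.}
Let $A\subset\V_j$ and $B\subset U(\nt_+)_j$ be the spans of the PBW monomials with at most $l$ factors. Both have codimension $p(j,l)$. Consider the linear map
\[
\tau\colon A\to V((z))/z^{nl+1}V[[z]],\qquad\tau(a)=Y(a,z)v .
\]
We bound its rank from above and from below.

Let $a\in A$ be a monomial with $p\le l$ factors. By \eqref{field}, the coefficient of $z^s$ in $Y(a,z)v$ is a finite linear combination of vectors obtained by applying $p$ modes to $v$. Their indices add up to $-s-j$, so their total degree is $np+s+j$. Thus this coefficient lies in $F_{s+j+nl}V$. Only the exponents $s\le nl$ matter for $\tau$, and so
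\begin{equation}\label{upper}
\operatorname{rank}\tau\le\sum_{i=0}^{j+2nl}\dim F_iV .
\end{equation}

For $x\in\g$ and $m\ge1$ consider the operator
\[
X(x,m)=x\otimes t^n(t-z)^m=\sum_{i=0}^m\binom mi(-z)^{m-i}x_{n+i}
\]
on $V((z))$. It commutes with $z$, preserves every subspace $z^sV[[z]]$, and kills $v$. Formula \eqref{comm} says that, for a polynomial $f(t)$, the commutator $[x\otimes f,Y(a,z)]$ is the sum of the fields $Y(x_ia,z)$ multiplied by the Taylor coefficients of $f$ at $t=z$. Consequently
\begin{equation}\label{move}
X(x,m)\,Y(a,z)v=\sum_{i=0}^n\binom ni z^{n-i}\,Y(x_{m+i}a,z)v,\qquad a\in\V .
\end{equation}

Now let $a\in\V_j$, and let $u=x^1_{m_1}\cdots x^p_{m_p}$ be a monomial in $U(\nt_+)_j$. Apply \eqref{move} $p$ times. A term in which some $i$ is positive lowers the weight of $a$ by more than $j$, so it vanishes. What remains is
\begin{equation}\label{recover}
X(x^1,m_1)\cdots X(x^p,m_p)\,Y(a,z)v=z^{np}\langle u,a\rangle\,v .
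\end{equation}
If $\tau(a)=0$, the left side lies in $z^{nl+1}V[[z]]$. For $p\le l$ this forces $\langle u,a\rangle=0$. So the kernel of $\tau$ is orthogonal to $B$. The pairing \eqref{pairing} is perfect, hence $\dim\ker\tau\le p(j,l)$ and
\[
\operatorname{rank}\tau\ge p(j)-2p(j,l).
\]
Together with \eqref{upper} this proves \eqref{key}. \qed

\subsection{Supports of subquotients}
We use the terminology of the appendix. In particular, a prime ideal of $R$ is {\em finite} if it is extended from a polynomial ring in finitely many of the variables.

\begin{theorem}\label{tsupport}
Let $V\in\Sm_\ka$ be generated by finitely many vectors killed by $\nt_+^n$, and let $N\subsetneq N'$ be submodules of $V$. Then there is a finite prime $P\subset R$ of height at most $C$ such that
\[
I(N)_P\ne I(N')_P .
\]
\end{theorem}

\begin{proof}
Suppose that there is no such prime. By Lemma \ref{lapprox} there is a finitely generated graded $J\subset I(N)$ with $J_P=I(N)_P$ for all finite primes $P$ of height at most $C$. Then $J_P=I(N')_P$ for these primes as well, and Lemma \ref{lsat}(i) gives $I(N')\subset J^{[C]}$. By \eqref{grsub}, $\gr(N'/N)$ is a graded subquotient of $J^{[C]}/J$. Lemma \ref{lsat}(ii) now yields
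\[
h_{N'/N}(q)=O\bigl((1-q)^{C+1}\bigr)\Phi(q),\qquad q\to1 .
\]
This contradicts Theorem \ref{tgrowth} for $W=N'/N$.
\end{proof}

\section{The Noetherian property and nonvanishing of smooth duals}

\subsection{Main result}

\begin{theorem}\label{tmain}
Assume that $\V$ is irreducible, for instance that $\ka\notin\Q_{\ge0}$. Then every finitely generated $V\in\Sm_\ka$ is Noetherian. If the generators of $V$ are killed by $\nt_+^n$, then the Krull dimension of $V$ is at most $4nd+2$.
\end{theorem}

Krull dimension is meant in the sense of Gabriel and Rentschler. The zero module has dimension $-1$. A module has dimension at most $\alpha\geq 0$ if, in every descending chain of submodules, all but finitely many factors have dimension less than $\alpha$.

\begin{proof}
Choose $n$ such that $\nt_+^n$ kills the generators of $V$, and let $N\subset V$ be a submodule. By Lemma \ref{lapprox} there is a finitely generated graded $J\subset I(N)$ which agrees with $I(N)$ at all finite primes of height at most $C$. Take finitely many homogeneous generators of $J$, and lift their images in $\gr N$ to elements of $N$. Let $N_0$ be the submodule generated by the lifts. Then
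\[
J\subset I(N_0)\subset I(N),
\]
so $I(N_0)$ and $I(N)$ agree at all finite primes of height at most $C$. Theorem \ref{tsupport} implies $N=N_0$. Thus $V$ is Noetherian.

For $N\subsetneq N'\subset V$ let $c=c(N,N')$ be the least height of a finite prime at which $I(N)$ and $I(N')$ differ. By Theorem \ref{tsupport}, $0\le c\le C$. We show by descending induction on $c$ that $N'/N$ has Krull dimension at most $C-c$.

Choose $J\subset I(N)$ as in Lemma \ref{lapprox} for this $c$. Then $I(N')\subset J^{[c-1]}$ by Lemma \ref{lsat}(i). By Lemma \ref{lsat}(iii), the module $J^{[c-1]}/J$ is nonzero at only finitely many finite primes of height at most $c$, and it has finite length at each of them. Let $N_1\supset N_2\supset\cdots$ be a chain between $N'$ and $N$. For large $i$, the modules $I(N_i)$ and $I(N_{i+1})$ then agree at all finite primes of height at most $c$. So either $N_i=N_{i+1}$, or $c<c(N_{i+1},N_i)\le C$. In both cases $N_i/N_{i+1}$ has Krull dimension less than $C-c$.
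\end{proof}

\begin{corollary}\label{cmain}
Under the assumption of Theorem \ref{tmain} the following hold.

(i) The Grothendieck category $\Sm_\ka$ is locally Noetherian, and its finitely generated objects form a Serre subcategory.

(ii) Every finitely generated smooth module, and in particular every irreducible one, has a left resolution by finite direct sums of the modules $\V^{(n)}$, $n\geq 1$.

(iii) For every finitely generated module $M$ over $\g[t]/t^n\g[t]$, the induced module $U(\gt)\otimes_{U(\g[t]\oplus\C K)}M$ is Noetherian.
\end{corollary}

\begin{proof}
The modules $\V^{(n)}$ generate $\Sm_\ka$ and are Noetherian, which gives (i). For (ii), cover the module by a finite sum of them. The kernel is again finitely generated, so the step can be repeated. The module in (iii) is smooth and finitely generated.
\end{proof}

In particular, the affinization $\mathcal{AFF}(\mathcal C)_\ka$ of \cite{Y1,Y2} is an abelian category for every Serre subcategory $\mathcal C$ of finitely generated $\g$-modules that is stable under tensoring with finite dimensional modules. The objects of $\mathcal C$ need not have finite length or be finite over the center of $U(\g)$.

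\begin{remark}\label{rlevels}
The hypothesis on the level cannot simply be dropped. At $\ka=0$ the module $\V$ is free over its endomorphism ring, which is a polynomial ring in infinitely many variables \cite{EF}. So $\V$ is not Noetherian.

There is also an obstruction at positive integral levels. Lusztig \cite{Lu} showed that the $W$-graph of the affine Weyl group of type $B_2$ is not locally finite. In a regular block of $\mathcal O$ at positive level, the edges of this graph record the groups $\operatorname{Ext}^1$ between irreducible modules, see \cite{SVV}. The radical of some Verma module then has infinitely many nonisomorphic irreducible quotients, and is not finitely generated. This remark is not used elsewhere.
\end{remark}

\subsection{Smooth duals}
Let $\sharp$ denote the twist by the automorphism $x_i\mapsto(-1)^ix_{-i}$, $K\mapsto-K$. The {\em smooth dual} of $V\in\Sm_\ka$ is the submodule
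\[
V^\vee=\bigcup_{m\ge1}\,(V/\nt_-^mV)^*\subset(V^*)^\sharp .
\]
It belongs to $\Sm_\ka$. For an affine Harish-Chandra module it contains both the dual module and the affine Jacquet module of \cite{Y2}.

\begin{theorem}\label{tdual}
Assume that $\V$ is irreducible. For every finitely generated $V\in\Sm_\ka$,
\[
\bigcap_{m\ge1}\nt_-^mV=0 .
\]
Thus $V^\vee$ separates the vectors of $V$, and $V\mapsto V^\vee$ is faithful on finitely generated modules. In particular, if $V\ne0$, then $V/\nt_-^mV\ne0$ for all large $m$.
\end{theorem}

\begin{proof}
Call the intersection $W$. It is a submodule, because $x_i\,\nt_-^mV\subset\nt_-^{m-|i|}V$ for $m>|i|$. Suppose that $W\ne0$. Choose $n$ and a standard filtration of $V$, and write $I=I(0)$, so that $\gr V=E/I$.

\smallskip
{\em Step 1: a symbol which survives at a prime.} By Theorem \ref{tsupport} there are a finite prime $P$ of height at most $C$ and a homogeneous $\xi\in I(W)$, say of degree $j$, with
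\begin{equation}\label{notin}
\xi\notin I_P .
\end{equation}
Let $w\in W\cap F_jV$ have the image of $\xi$ as its symbol.

Put $c=C+(n-1)d$ and choose $J\subset I$ by Lemma \ref{lapprox} for this $c$. Take $k\ge n$ so large that $P$, $J$ and $\xi$ are defined over the subring $R_k$ generated by the variables of degree at most $k$. The remaining variables are the symbols of the modes in $\nt_-^m$, where $m=k-n+1$. We have $I\subset J^{[c]}$ and $J^{[c]}/J=T\otimes_{R_k}R$, where $\mathfrak b=\Ann T$ is a graded ideal of $R_k$ of height greater than $c$.

\smallskip
{\em Step 2: a polynomial in the modes $x_i$, $i\le0$.} Let $R_k^-\subset R_k$ be generated by the symbols of these modes. The ring $R_k$ has $(n-1)d$ further variables. We claim that there is a homogeneous $f\in R_k^-$ with
\begin{equation}\label{f}
f\notin P,\qquad fI\subset J .
\end{equation}
It suffices to see that the graded ideal $\mathfrak b\cap R_k^-$ is not contained in $\p=P\cap R_k$. If it were, we would have
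\begin{align*}
\dim R_k/\p&\le\dim R_k^-/(\mathfrak b\cap R_k^-)+(n-1)d\\
&\le\dim R_k/\mathfrak b+(n-1)d<\dim R_k-C .
\end{align*}
This is impossible, since $\p$ has height at most $C$. Let $\delta=\deg f$, and lift $f$ to $\hat f\in U(\g[t^{-1}])$, a combination of products of modes of total degree $\delta$.

\smallskip
{\em Step 3: Koszul homology.} Filter the Chevalley complex $\Lambda^\bullet\nt_-^m\otimes V$ by total degree, and denote its differential by $\partial$. The associated graded complex is the Koszul complex of $\gr V$ over $S(\nt_-^m)$.

Since $\nt_-^m$ is an ideal in $\g[t^{-1}]$, the element $\hat f$ acts on the Chevalley complex and commutes with $\partial$. It raises the filtration by at most $\delta$. The adjoint action of $x_i$ raises degrees only by $-i<\deg x_i$, so the symbol of $\hat f$ is multiplication by $f$.

The module $E/J$ is free over $S(\nt_-^m)$. Hence the first Koszul homology of $E/I$ embeds in the zeroth Koszul homology of $I/J$. By \eqref{f} it is killed by $f$.

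\smallskip
{\em Step 4: the contradiction.} As $w\in\nt_-^mV$, we can write $w=\partial y$ with $y\in F_{j+s}(\nt_-^m\otimes V)$ for some $s\ge0$. If $s>0$, the symbol of $y$ in degree $j+s$ is a Koszul cycle, so its product with $f$ is a boundary. Thus there is a $2$-chain $y'$ with
\[
\hat fw=\partial(\hat fy-\partial y'),\qquad\hat fy-\partial y'\in F_{j+\delta+s-1}(\nt_-^m\otimes V).
\]
Here $\hat fw\in F_{j+\delta}V$, so the excess $s$ has dropped by one. After $s$ steps we find that $\hat f^sw$ is the boundary of a chain in $F_{j+s\delta}$. Passing to symbols gives $f^s\xi\in I+\nt_-^mE$. By \eqref{f},
\[
f^{s+1}\xi\in J+\nt_-^mE .
\]
Set the variables from $\nt_-^m$ equal to zero. Since $f$, $\xi$ and $J$ are defined over $R_k$, we obtain $f^{s+1}\xi\in J\subset I$. As $f\notin P$, this contradicts \eqref{notin}.
\end{proof}

\begin{remark}
The integer $m$ has to depend on $V$. Let $\g=\mathfrak{sl}_2$ and let $M$ be an irreducible weight module on which $e$ is bijective. Then $e_0$ is bijective on the induced $\gt$-module. After a twist by spectral flow, any prescribed $e_{-m}$ is bijective.
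\end{remark}

\section{Extension to freely generated vertex algebras}

In this section $\V=\bigoplus_j\V_j$ is a purely even vertex algebra graded by conformal weights $j\in\frac1e\Z_{\ge0}$, for some positive integer $e$. We assume that $\V$ is freely generated by homogeneous elements $a^1,\dots,a^d$ of weights $\Delta_i>0$. This means that the ordered monomials in the modes $a^i_{(p)}$, $p\le-1$, applied to $\one$, form a basis. The mode $a^i_{(p)}$ lowers the weight by $p+1-\Delta_i$. Modules are not required to be graded.

\begin{theorem}\label{tvertex}
If $\V$ is irreducible as a module over itself, then every finitely generated $\V$-module is Noetherian and has finite Krull dimension.
\end{theorem}

When $\V$ has a conformal vector, the hypothesis says that $\V$ is simple. For the Virasoro vertex algebra it holds exactly when the central charge is not $1-6(p-q)^2/pq$ with coprime $p,q\ge2$, see \cite{GK}. The universal $W$-algebras of $\g$ with the Dynkin grading are freely generated by fields of positive weight \cite{KW}. So the theorem applies to them at every noncritical level where they are simple.

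\begin{proof}
Fix a multiple $\nu\ge2$ of $e$ and set
\[
\deg a^i_{(p)}=\nu\Delta_i-p-1\in\Z .
\]
For $\nu$ large, the generators of a given finitely generated module are killed by all modes of degree $\le0$. Each $a^i$ has one mode in every positive degree, so the ring $R$ and the series $\Phi(q)$ are as before. Define $\nu$-filtrations and standard filtrations as in section 2.3, using these degrees.

The proofs of Theorems \ref{tsupport} and \ref{tmain} use only Lemma \ref{lstandard}, Theorem \ref{tgrowth} and the appendix. It is therefore enough to prove the first two of these in the present setting, with some exponent $C$ depending only on $\V$ and $\nu$.

\smallskip
{\em Step 1: reordering.} Call the sum of the $\Delta_i$ over the factors of a monomial its {\em mass}. Let $b\in\V_j$ be a basis monomial of mass $\mu$, so that $\mu\le j$. By the analog of \eqref{field}, the coefficient of $z^s$ in $Y(b,z)$ is a sum of products of modes of mass $\mu$ and degree
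\begin{equation}\label{degree}
(\nu-1)\mu+j+s\le\nu j+s .
\end{equation}
This sum is finite on each vector. Apply this to
\[
[a^i_{(p)},a^{i'}_{(p')}]=\sum_{k\ge0}\binom pk\bigl(a^i_{(k)}a^{i'}\bigr)_{(p+p'-k)},
\]
where $j=\Delta_i+\Delta_{i'}-k-1$ and $s=k-p-p'-1$. In the $k$-th term the mass has dropped by at least $k+1$, and the degree by at least $(\nu-1)(k+1)\ge1$.

Fix any total order on the modes. By induction on the mass, a product of modes applied to a vector equals the ordered product plus a finite combination of ordered products of smaller degree. Lemma \ref{lstandard} now follows as before.

\smallskip
{\em Step 2: the pairing.} Let $0\ne a\in\V_j$. By irreducibility, $\one$ is a combination of products of modes applied to $a$. Order these so that the modes which raise the weight stand on the left, followed by those which preserve it. Since $\V_0=\C\one$, some ordered monomial $u$ in weight lowering modes satisfies $ua=\langle u,a\rangle\one\ne0$. Hence the functionals $\langle u,\cdot\rangle$ span $\V_j^*$.

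Let $p_-(j,l)$ be the number of basis monomials of $\V_j$ with more than $l$ factors. Let $p_+(j,l)$ be the number of ordered monomials in weight lowering modes which lower the weight by $j$ and have more than $l$ factors. The monomials with at most $l$ factors span a subspace $A\subset\V_j$ of codimension $p_-(j,l)$, and a subspace $B\subset\V_j^*$ of codimension at most $p_+(j,l)$.

\smallskip
{\em Step 3: the rank estimate.} Let $V$ be generated by a vector $v\ne0$ killed by the modes of degree $\le0$. Put $\nu_i=\nu\Delta_i-1\geq 0$ and $L=\nu\max_i\Delta_i$. A weight lowering mode $a^i_{(p)}$ has $p\ge0$. Attach to it the operator
\[
X(i,p)=\sum_{k=0}^p\binom pk(-z)^{p-k}a^i_{(\nu_i+k)},
\]
which corresponds to the polynomial $t^{\nu_i}(t-z)^p$. It kills $v$, and as in \eqref{move}
\[
X(i,p)\,Y(a,z)v=\sum_{k=0}^{\nu_i}\binom{\nu_i}kz^{\nu_i-k}\,Y(a^i_{(p+k)}a,z)v .
\]
So \eqref{recover} holds with $z^{np}$ replaced by $z^{\sum\nu_i}$, the sum being over the factors of $u$. If $u$ has at most $l$ factors, this exponent is at most $Ll$. Hence the kernel of the map $a\mapsto Y(a,z)v$ modulo $z^{Ll+1}V[[z]]$ on $A$ is orthogonal to $B$.

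By \eqref{degree}, for $a\in A$ the coefficient of $z^s$ in $Y(a,z)v$ lies in $F_{s+\lfloor j\rfloor+Ll}V$. We conclude that
\[
\dim\V_j-p_-(j,l)-p_+(j,l)\le\sum_{i=0}^{\lfloor j\rfloor+2Ll}\dim F_iV .
\]
Multiplying by $q^j$ and summing over $j\in\frac1e\Z_{\ge0}$, we get
\begin{equation}\label{summed2}
\sum_j\bigl(\dim\V_j-p_-(j,l)-p_+(j,l)\bigr)q^j\le\frac{e\,q^{-2Ll}\,h_V(q)}{(1-q)^2}.
\end{equation}

\smallskip
{\em Step 4: the choice of $l$.} With $\beta=\sum_i(\lceil\Delta_i\rceil-1)$, free generation gives
\[
\sum_j\dim(\V_j)\,q^j=\prod_{i=1}^d\prod_{k\ge0}(1-q^{\Delta_i+k})^{-1}\ge(1-q)^\beta\,\Phi(q).
\]
For each $i$, the successive modes $a^i_{(p)}$ entering $p_-$, and likewise those entering $p_+$, change the weight by at least $1/e$, $1+1/e$, $2+1/e,\dots$. As in \eqref{tail},
\[
\sum_jp_\pm(j,l)\,q^j\le q^{l/2e}(1-q^{1/2e})^{-d}\,\Phi(q).
\]
Let $l$ be the least positive integer with $q^{l/2e}\le\frac14(1-q)^\beta(1-q^{1/2e})^d$. The left side of \eqref{summed2} is then at least $\frac12(1-q)^\beta\Phi(q)$. By minimality, $q^{2Ll}\ge c'(1-q)^{4eL(\beta+d)}$ on $[1/2,1)$ for a constant $c'>0$.

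This proves the inequality of Theorem \ref{tgrowth} for $V$, with
\[
C=4eL(\beta+d)+\beta+2 .
\]
The passage to an arbitrary nonzero module with a $\nu$-filtration is the first paragraph of the proof of Theorem \ref{tgrowth}.
\end{proof}

\section{Appendix: Polynomial rings in infinitely many variables}

Here we prove the facts of commutative algebra used above. They are elementary, and related results on Noetherian localizations can be found in \cite{GH}.

Let $R$ be a polynomial ring over $\C$ with $d$ variables in each positive degree, and let $R_k$ be the subring generated by the variables of degree at most $k$. Put $E=R^r$ and $E_k=R_k^r$, with generators in degree $0$.

A prime $P\subset R$ is {\em finite} if $P=\p R$ for a prime $\p$ of some $R_k$. Its height is the height of $\p$, which does not depend on $k$. Such a $P$ contains no nonzero polynomial in the variables of degree greater than $k$. So $R_P$ is a localization of a polynomial ring in finitely many variables over a field, and is Noetherian. For $\xi\in E$ and a submodule $I\subset E$, we write $\xi\in I_P$ if $s\xi\in I$ for some $s\notin P$.

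Let $J\subset E$ be a finitely generated graded submodule. Fix $k$ such that $J$ is generated by $J_k=J\cap E_k$. For an integer $c\ge-1$, take a minimal primary decomposition of $J_k$ in $E_k$ with graded components. Let $J_k'$ be the intersection of the components whose primes have height at most $c$, the empty intersection being $E_k$. Set
\[
J^{[c]}=RJ_k',\qquad T=J_k'/J_k .
\]
Then $T$ is a finitely generated graded $R_k$-module, all its associated primes have height greater than $c$, and $J^{[c]}/J=T\otimes_{R_k}R$.

\begin{lemma}\label{lsat}
(i) If $\xi\in E$ lies in $J_P$ for all finite primes $P$ of height at most $c$, then $\xi\in J^{[c]}$.

(ii) The Hilbert series of $J^{[c]}/J$ is $O\bigl((1-q)^{c+1}\bigr)\Phi(q)$ as $q\to1$.

(iii) There are only finitely many finite primes $P$ of height at most $c+1$ with $(J^{[c]}/J)_P\ne0$. At each of them this localization has finite length.
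\end{lemma}

\begin{proof}
(i) Let $Q$ be one of the components of $J_k'$, with prime $\p$. Then $s\xi\in RQ$ for some $s\notin\p R$. A primary submodule stays primary after adjoining variables, so $\xi\in RQ$. Since $R$ is free over $R_k$, the intersection of the modules $RQ$ is $RJ_k'$.

(ii) The series in question is
\[
h_T(q)\,\Phi(q)\prod_{i=1}^k(1-q^i)^d,
\]
where $h_T$ is the Hilbert series of $T$. By the Hilbert--Serre theorem, the pole of $h_T$ at $q=1$ has order $\dim T\le kd-c-1$.

(iii) If $(T\otimes_{R_k}R)_P\ne0$, then $P$ contains $\Ann T$, hence one of its finitely many minimal primes $\p$. The height of $\p$ is at least $c+1$, so $P=\p R$. The localization is then a finitely generated module over the Noetherian local ring $R_P$, and it is killed by a power of $P$.
\end{proof}

\begin{lemma}\label{lapprox}
For every graded submodule $I\subset E$ and every $c\ge-1$ there is a finitely generated graded submodule $J\subset I$ such that $J_P=I_P$ for all finite primes $P$ of height at most $c$.
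\end{lemma}

\begin{proof}
For $c=-1$ take $J=0$. Suppose that $J$ has the property for $c-1$. Then $I\subset J^{[c-1]}$ by Lemma \ref{lsat}(i). By Lemma \ref{lsat}(iii), the modules $J$ and $I$ differ at only finitely many finite primes $P$ of height at most $c$. Each $R_P$ is Noetherian, so $I_P$ is generated by finitely many homogeneous elements of $I$. Adjoining all these elements to $J$ gives the required submodule.
\end{proof}

\end{document}
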